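\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[ruled]{algorithm}
\usepackage{algpseudocode}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Quasi-Polynomial Reconstruction of Read-Once\\ Algebraic Branching Programs in an Unknown Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the reconstruction of read-once oblivious algebraic branching programs (ROABPs). The input is a black box for an $n$-variate polynomial $F$ of individual degree at most $d$ that has an ROABP of width $w$, and the task is to output an explicit circuit for $F$.
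This takes polynomial time when the order in which the program reads its variables is given.
We treat the case of an unknown order, in the worst case, and give:
$(1)$ a randomized algorithm that outputs an arithmetic circuit for $F$ in time $2^{\operatorname{polylog}(nwd)}$; and
$(2)$ a randomized algorithm that finds a variable order, with running time and resulting width both at most $2^{n^{12/13}\operatorname{polylog}(nwd)}$.
Both extend to tree tensor networks over an unknown tree.
They rest on a structural theorem: every Boolean combination of $L$ cuts of rank at most $w$ has rank at most $2^{\operatorname{poly}(L,\log(nwd))}$.
To our knowledge, earlier algorithms for an unknown order either take time exponential in $n$ or apply only to generic programs.
\end{abstract}

\section{Introduction}\label{sec:intro}
We study the problem of reconstructing a read-once oblivious algebraic branching program (ROABP).
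Let $V$ be a set of $n\geq 2$ variables, and let $F\in\F[V]$ have degree at most $d\geq 1$ in each of them.
An ROABP of width $w$ for $F$, in the order $x_1,\ldots,x_n$ of $V$, is an expression
\[
F=M_1(x_1)\,M_2(x_2)\cdots M_n(x_n),
\]
where $M_i$ is a matrix of univariate polynomials with at most $w$ rows and columns, $M_1$ has one row, and $M_n$ has one column.
Given the ability to evaluate $F$, we wish to write down a small circuit that computes it.

The width is governed by the ranks of cuts.
For $S\subseteq V$, let $\rk(S)$ be the least $R$ such that $F$ is a sum of $R$ products, each of a polynomial in $S$ and a polynomial in $V\setminus S$.
Nisan~\cite{Nisan91} showed that the least width of an ROABP for $F\neq 0$ in a given order is the largest value of $\rk$ on a prefix of that order.
Finding a good order is thus a linear ordering problem, and the choice of order can change the width from a constant to an exponential in $n$.

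When the order is given, reconstruction is well understood.
The algorithms of Beimel, Bergadano, Bshouty, Kushilevitz and Varricchio~\cite{BBBKV00} and of Klivans and Shpilka~\cite{KS06} recover an ROABP in randomized time polynomial in $n$, $w$ and $d$.

When the order is unknown, dynamic programming over subsets of $V$ finds it in time $2^n\operatorname{poly}(n,w,d)$.
Bhargava, Dutta, Ghosh and Tengse~\cite{BDGT24} proved that finding an optimal order is NP-hard.
They also gave an algorithm for \emph{generic} ROABPs, which runs in polynomial time when $w$ is polynomial in $d$ and in time $n^{O(\log w)}$ when $d$ is constant.
Their guarantee excludes a lower-dimensional set of programs.
We know of no published subexponential algorithm that handles every ROABP of polynomial width, even if it may output an arbitrary circuit.
This paper gives a quasi-polynomial one.

\paragraph*{Black-Box Model.}
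The algorithm receives $n$, $w$ and $d$, and may evaluate $F$ at points of its choice.
An evaluation or a field operation takes one step.
The characteristic is arbitrary, but we assume that we can sample from a subset of $\F$ of size $2^{\operatorname{polylog}(nwd)}$.
For a small finite field this means, as usual, that we work over an extension and that the black box accepts points from it.
Logarithms are to base $2$, and we write $\Lambda\triangleq\log(nwd)$.

\subsection{Our Results}\label{sec:results}
Our algorithms need less than a good order.
Call $F$ \emph{$w$-splittable} if for every $A\subseteq V$ with $|A|\geq 2$ there is a set $S\subseteq V$ with
\[
\rk(S)\leq w \qquad\text{and}\qquad |A|/3\leq |S\cap A|\leq 2|A|/3 .
\]
A polynomial with an ROABP of width $w$ is $w$-splittable, since one can take $S$ to be a prefix.
So is a \emph{tree tensor network} of bond dimension $w$, that is, a polynomial whose variables are the leaves of a subcubic tree in which every edge defines a cut of rank at most $w$.
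Here $S$ is given by a centroid edge for the leaves in $A$.

Our main result is the following.

\begin{theorem}\label{thm:reconstruct}
There is a randomized algorithm that, given black-box access to a $w$-splittable polynomial $F$, runs in time $2^{O(\Lambda^{51})}$ and with probability at least $2/3$ outputs a division-free arithmetic circuit that computes $F$.
In particular, ROABPs in an unknown order and tree tensor networks over an unknown tree can be reconstructed in quasi-polynomial time.
\end{theorem}

The circuit in Theorem~\ref{thm:reconstruct} has quasi-polynomial size, but it need not be an ROABP.
We have not tried to reduce the exponent $51$.
If an order is required, we obtain a weaker bound, which is still subexponential for polynomial $w$ and $d$.

\begin{theorem}\label{thm:order}
There is a randomized algorithm that, given black-box access to a $w$-splittable polynomial $F$, runs in time $2^{O(n^{12/13}\Lambda^{51})}$ and with probability at least $2/3$ outputs an order in which $F$ has an ROABP of width $2^{O(n^{12/13}\Lambda^{51})}$.
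\end{theorem}

We do not know whether an order of quasi-polynomial width can be found in quasi-polynomial time.

Both algorithms depend on a structural fact about rank.
A set \emph{separates} two variables if it contains exactly one of them.
A set $X\subseteq V$ is a \emph{Boolean combination} of $S_1,\ldots,S_L$ if every $x\in X$ and $y\in V\setminus X$ are separated by some $S_i$.

\begin{theorem}\label{thm:boolean}
There is an absolute constant $c\geq 1$ with the following property.
Let $F$ be a polynomial over any field, in at most $n$ variables and of individual degree at most $d$, and let $\ell\triangleq\lceil\log(nd+1)\rceil$.
Let $k,L\geq 1$ be integers.
If $S_1,\ldots,S_L$ each have rank at most $2^k$, then every Boolean combination $X$ of them satisfies
\[
\rk(X)\leq 2^{c\,(Lk\ell)^{12}} .
\]
\end{theorem}

For example, if $O(\log n)$ cuts of polynomial rank separate all pairs of variables and $d$ is polynomial, then $F$ has quasi-polynomial width in \emph{every} order.

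\subsection{Our Techniques}\label{sec:techniques}
\paragraph*{Algorithmic Approach.}
We start from an idea of Abboud and Schwartz~\cite{AS26}, who use it to minimize the sum of a submodular function $f$ over the prefixes of an order.
To split a piece $A$, they use a \emph{global} cut of the whole ground set, which has to be balanced only on $A$.
Each prefix of the resulting order is then a read-once formula in these cuts, so its cost is at most the sum of their costs.

That last step uses only that $f(S\cup T)$ and $f(S\cap T)$ are at most $f(S)+f(T)$.
The function $\log\rk$ satisfies these two inequalities although it is not submodular~\cite{CHLW14}.
The recursion of~\cite{AS26} therefore reduces order-finding to finding balanced global cuts of low rank.
However, their routine for finding such cuts, due to Svitkina and Fleischer~\cite{SF11}, minimizes submodular functions, and so it does not apply to rank.

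We replace it by a linear program in the style of Sherali and Adams~\cite{SA90}.
The program asks for a metric on $V$ that looks, on every set of polylogarithmically many variables, like an average of low-rank cuts.
Ball growing then yields two far-apart sets $X$ and $Y$ of linear size, and leaves a set $W$ of undecided variables.
We show that $F$ has quasi-polynomial rank between $X$ and $Y$ when the variables of $W$ are treated as scalars.

For reconstruction, the variables of $W$ never have to be assigned a side.
Low rank between $X$ and $Y$ expresses $F$ through few restrictions in which $X$ or $Y$ is fixed, and each of these has at most $0.9n$ variables.
For order-finding we make $W$ small and pay for each of its variables, which is the reason for the weaker bound in Theorem~\ref{thm:order}.

\paragraph*{Structural Approach.}
It remains to see why far-apart sets have low rank.
High rank is always witnessed by polylogarithmically many variables.
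On a witness, the linear program supplies a few low-rank cuts, and the part of $X$ in the witness is a Boolean combination of them.
This combination is arbitrary, and a formula for it may be longer than the number of variables in the witness.
The bound in terms of formula size is then useless.
Theorem~\ref{thm:boolean} fills this gap by extending the principle of~\cite{AS26} from read-once formulas to all Boolean functions.

To prove it, we arrange the variables in a grid with many short rows and few columns.
The rows are intervals of the order that the recursion of~\cite{AS26} produces from the given cuts, so each row has low rank.
The columns come from hashing, and any union of columns has low rank because there are few columns.
If some cut had very high rank, then the low rank of the rows would force most of that rank to arise within rows.
A random union of columns splits each row like an independent sample, so it would collect a share of this rank from every row.
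With enough rows, this contradicts the bound for unions of columns.

\subsection{Related Work}\label{sec:related}
The hardness result of~\cite{BDGT24} is an approximation-preserving reduction from cutwidth.
Together with a recent theorem of Bonnet~\cite{Bonnet26}, it rules out approximating the optimal width within a constant factor unless $\mathrm{P}=\mathrm{NP}$.
Cutwidth itself can be approximated within $O(\log n)$, as shown by Anand~\cite{Anand26}.
For integer-valued symmetric submodular functions, good tree-like decompositions can be found by the algorithms of Oum and Seymour~\cite{OS06} and of Korhonen and Oum~\cite{KO26}.
These rely on submodularity, which $\log\rk$ lacks.

For identity testing, quasi-polynomial algorithms in an unknown order are known; see Forbes, Saptharishi and Shpilka~\cite{FSS14} and Agrawal, Gurjar, Korwar and Saxena~\cite{AGKS15}.
They show that few evaluations determine $F$, but do not compute $F$ from those evaluations.
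We borrow a tool from this area.
Lemma~\ref{lem:basis} is a form of rank concentration~\cite{ASS13,FSS14}, close to the cone-closed bases of Forbes, Ghosh and Saxena~\cite{FGS18}.
Lemma~\ref{lem:extract} uses it as a linear-algebraic analogue of the Sauer--Shelah lemma~\cite{Sauer72}.

In numerical analysis, ROABPs are called tensor trains~\cite{Oseledets11}, and tree tensor networks are called hierarchical Tucker decompositions~\cite{HK09}.
The identity~\eqref{eq:skeleton} below is the skeleton decomposition used in that literature~\cite{GTZ97}, applied over a function field.

\paragraph*{Paper Organization.}
Section~\ref{sec:prelim} collects the tools.
Section~\ref{sec:reconstruct} proves Theorem~\ref{thm:reconstruct} assuming Theorem~\ref{thm:boolean}, which is proved in Section~\ref{sec:boolean}.
Section~\ref{sec:order} proves Theorem~\ref{thm:order}.
The proofs of three standard lemmas are in Appendix~\ref{app:prelim}.

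\section{Preliminaries}\label{sec:prelim}
Throughout, $\ell\triangleq\lceil\log(nd+1)\rceil$.
Every polynomial to which we apply the lemmas of this section has at most $n$ variables and individual degree at most $d$.

\paragraph*{Rank of a Partial Cut.}
Let $X,Y\subseteq V$ be disjoint, and let $\K\triangleq\F(V\setminus(X\cup Y))$ be the field of rational functions in the other variables.
We define $\rk_F(X,Y)$ as the least $R$ for which
\[
F=\sum_{a=1}^R g_ah_a \qquad\text{with } g_a\in\K[X] \text{ and } h_a\in\K[Y].
\]
Equivalently, it is the rank over $\K$ of the \emph{coefficient matrix}, whose rows are indexed by monomials in $X$ and whose columns are indexed by monomials in $Y$.
It does not change when the field is extended.
In a shortest decomposition the $g_a$ are linearly independent, and so are the $h_a$.
We have $\rk_F(S)=\rk_F(S,V\setminus S)$, and we omit the subscript when $F$ is clear.

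\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item If $X'\subseteq X$ and $Y'\subseteq Y$, then $\rk(X',Y')\leq\rk(X,Y)$.
\item If $G$ arises from $F$ by substituting constants for the variables outside $U$, then $\rk_G(S\cap U)\leq\rk_F(S)$ for all $S\subseteq V$. In particular, if $F$ is $w$-splittable then so is $G$.
\item If $v\notin X\cup Y$, then $\rk(X,Y\cup\{v\})\leq(d+1)\rk(X,Y)$.
\item $\rk(V)\leq 1$ and $\rk(V\setminus S)=\rk(S)$. Moreover, $\rk(S\cap T)$ and $\rk(S\cup T)$ are at most $\rk(S)\rk(T)$.
\end{enumerate}
\end{lemma}

The inequalities in (iv) appear in Cadney, Huber, Linden and Winter~\cite{CHLW14}.

\paragraph*{Formulas over Global Cuts.}
By Lemma~\ref{lem:basic}(iv), if a formula built from unions, intersections and complements has $s$ leaves, each a set of rank at most $2^k$, then it defines a set of rank at most $2^{sk}$.
The next lemma is the read-once argument of~\cite{AS26}, stated for rank.

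\begin{lemma}[after Abboud and Schwartz~\cite{AS26}]\label{lem:prefix}
Fix an order of $V$ and a variable $v$.
Let $V=A_1\supseteq\cdots\supseteq A_{D+1}=\{v\}$ and $S_1,\ldots,S_D\subseteq V$.
Suppose that for every $i\leq D$ the set $A_{i+1}$ is $A_i\cap S_i$ or $A_i\setminus S_i$, and that $A_i\cap S_i$ precedes $A_i\setminus S_i$ in the order.
Then the prefix ending at $v$ has rank at most $\prod_{i=1}^D\rk(S_i)$.
\end{lemma}
\begin{proof}
Let $E_{D+1}\triangleq V$.
For $i=D,\ldots,1$, let $E_i\triangleq S_i\cap E_{i+1}$ if $v\in S_i$, and $E_i\triangleq S_i\cup E_{i+1}$ otherwise.
By downward induction, $E_i\cap A_i$ consists of the elements of $A_i$ that come no later than $v$.
Indeed, if $v\in S_i$ then all of $A_i\setminus S_i$ comes after $v$, and otherwise all of $A_i\cap S_i$ comes before $v$.
So $E_1$ is the prefix, and Lemma~\ref{lem:basic}(iv) applies.
\end{proof}

\paragraph*{Derivative Bases.}
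For $e\in\mathbb{N}^X$, the Hasse derivative $\partial^e g$ is the coefficient of $z^e$ in $g(x+z)$.
For $I\subseteq X$, let $e|_I$ be the vector that agrees with $e$ on $I$ and is zero elsewhere.
For a multilinear $g$ we identify $0/1$ vectors with sets and write $\partial^Jg$.

\begin{lemma}\label{lem:basis}
Let $g_1,\ldots,g_R\in\K[X]$ be linearly independent over a field $\K$.
There is a family $\cB\subseteq\mathbb{N}^X$ of size $R$ such that:
\begin{enumerate}[(i)]
\item the matrix $(\partial^e g_a)_{e\in\cB,\,a\leq R}$ is nonsingular over $\K(X)$; and
\item if $e\in\cB$ and $I\subseteq X$, then $e|_I\in\cB$.
\end{enumerate}
\end{lemma}

We call $\cB$ a \emph{derivative basis} of the span of $g_1,\ldots,g_R$.
It lets us extract, from a cut of high rank, a small set of variables that has full rank.

\begin{lemma}\label{lem:extract}
Let $X$ and $Y$ be disjoint, let $G\in\K[X\cup Y]$, and let $s\geq1$ be an integer with $\rk_G(X)\geq 2^{\ell s}$.
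There are a set $T\subseteq X$ of size $s$ and a polynomial $G'$ in the variables $T\cup Y$, over an extension of $\K$, such that:
\begin{enumerate}[(i)]
\item $G'$ is multilinear in $T$, and its degree in each variable of $Y$ is at most that of $G$;
\item $\rk_{G'}(T)=2^s$; and
\item $\rk_{G'}(S)\leq\rk_G(S,(T\cup Y)\setminus S)$ for every $S\subseteq T\cup Y$.
\end{enumerate}
In particular, $\rk_G(T,Y)\geq 2^s$.
\end{lemma}
\begin{proof}
Take a shortest decomposition $G=\sum_a g_ah_a$ across $X$, and a derivative basis $\cB$ for the $g_a$.
Every $e\in\cB$ has entries at most $d$, as otherwise its row in Lemma~\ref{lem:basis}(i) would vanish.
At most $(nd+1)^{s-1}<2^{\ell s}$ such vectors have fewer than $s$ nonzero entries.
By Lemma~\ref{lem:basis}(ii), some $e\in\cB$ therefore has a support $T$ of size exactly $s$.

Introduce a new variable $z_v$ for each $v\in T$, treat the old variables of $X$ as scalars, and set
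\[
G'\triangleq\sum_{I\subseteq T}\Big(\prod_{v\in I}z_v\Big)\,\partial^{e|_I}G
\]
over the field $\K(X)$.
We identify $z_v$ with $v$.
Property (i) is immediate.
For (ii), note that $\partial^{e|_I}G=\sum_a(\partial^{e|_I}g_a)h_a$.
The $h_a$ remain independent over $\K(X)$, and all vectors $e|_I$ lie in $\cB$.
Hence the $2^s$ polynomials $\partial^{e|_I}G$ are independent over $\K(X)$.

For (iii), the map $G\mapsto G'$ is linear over $\K(X\setminus T)$ and acts on each variable of $T$ separately.
It sends the product of a polynomial in $S$ and a polynomial in $(T\cup Y)\setminus S$ to a product of the same form.
Apply it to a shortest decomposition for this pair of sets.
The last assertion is (ii) together with (iii) for $S=T$.
\end{proof}

\paragraph*{Rank Tests.}
Ranks up to a given bound can be computed from the black box.

\begin{lemma}\label{lem:test}
Let $X,Y\subseteq V$ be disjoint, let $R\geq1$, and let $\Sigma\subseteq\F$ be finite.
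Choose assignments $\alpha_1,\ldots,\alpha_R$ to $X$, $\beta_1,\ldots,\beta_R$ to $Y$, and $\gamma$ to the other variables, with all entries uniform and independent in $\Sigma$.
The matrix $(F(\alpha_a,\beta_b,\gamma))_{a,b\leq R}$ has rank at most $\min\{R,\rk(X,Y)\}$, and equality holds with probability at least $1-Rnd/|\Sigma|$.
\end{lemma}

We take $|\Sigma|\geq 2Rnd$, repeat each test a number of times logarithmic in the total running time, and keep a trial of largest rank.
With probability at least $2/3$ all tests then succeed, and from now on we assume that they do.

\section{Quasi-Polynomial Reconstruction Algorithm}\label{sec:reconstruct}
The algorithm is built around one linear program.
Let $k\triangleq\max\{1,\lceil\log w\rceil\}$, and let $c$ be the constant of Theorem~\ref{thm:boolean}.
For $0<\delta\leq1$, define
\begin{equation}\label{eq:parameters}
L\triangleq\lceil 2\ln n/\delta\rceil,\qquad
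t\triangleq\lfloor c\,(Lk\ell)^{12}\rfloor+1,\qquad
q\triangleq(\ell+1)t,\qquad
R_\delta\triangleq 2^{\ell^2t}.
\end{equation}
Let $G$ be a $w$-splittable polynomial in the variables $U\subseteq V$, and let $A\subseteq U$ with $|A|\geq2$.
The program $\LP(G,A,\delta)$ asks for a number $\rho(u,v)$ for all $u,v\in U$.
For every $Q\subseteq U$ with $|Q|\leq q$, it also asks for a probability distribution $\mu_Q$ on
\[
\{S\subseteq Q\colon \rk_G(S,Q\setminus S)\leq w\}.
\]
The constraints are
\begin{align}
\Pr\nolimits_{S\sim\mu_Q}[S\text{ separates }u\text{ and }v]&=\rho(u,v) &&\text{for all such } Q \text{ and all } u,v\in Q,\label{eq:local}\\
\sum_{(u,v)\in A\times A}\rho(u,v)&\geq\tfrac49|A|^2.\label{eq:spread}
\end{align}

The program is feasible.
Take a global cut $S^\star$ of rank at most $w$ that is balanced on $A$, and let $\mu_Q$ be concentrated on $S^\star\cap Q$.
This is allowed by Lemma~\ref{lem:basic}(i).
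Since $q\geq3$, constraint~\eqref{eq:local} makes every feasible $\rho$ a pseudometric with values in $[0,1]$.
There are at most $(2n+1)^q$ pairs $(Q,S)$, and Lemma~\ref{lem:test} with $R=w+1$ decides which of them are allowed.
So a solution can be found in time $n^{O(q)}\operatorname{poly}(w,d)$.

Set
\[
\delta_0\triangleq\frac{1}{20\,(\lfloor\log_{1.1}n\rfloor+1)},
\]
and write $\rho(X,Y)$ for the least distance between a point of $X$ and a point of $Y$.
Algorithm~\ref{alg:reconstruct} is first called with $G=F$ and $U=V$.

\begin{algorithm}[t]
\caption{Reconstruction from Partial Cuts}
\label{alg:reconstruct}
\begin{algorithmic}[1]
\Require a black box for a $w$-splittable polynomial $G$ in the variables $U$
\Ensure a circuit for $G$
\State \textbf{if} $|U|\leq1$ \textbf{then} interpolate $G$ and \Return the result
\State solve $\LP(G,U,\delta_0)$ to obtain $\rho$
\State apply Lemma~\ref{lem:far} with $A=U$ to obtain $X$ and $Y$, and set $W\gets U\setminus(X\cup Y)$
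\State find $R=\rk_G(X,Y)$ and assignments with $M_0=(G(\alpha_a,\beta_b,\gamma))_{a,b\leq R}$ nonsingular\label{line:test}
\State \textbf{if} $R=0$ \textbf{then} \Return $0$
\State for all $a,b\leq R$, recursively reconstruct
\Statex \qquad $u_b\triangleq G(X,\beta_b,W)$,\quad $v_a\triangleq G(\alpha_a,Y,W)$,\quad $M_{ab}\triangleq G(\alpha_a,\beta_b,W)$
\State \Return a circuit for the part of degree at most $nd$ in $W-\gamma$ of\label{line:return}
\Statex \qquad $u^{\top}\sum_{i=0}^{nd}(I-M_0^{-1}M)^iM_0^{-1}v$
\end{algorithmic}
\end{algorithm}

\paragraph*{Analysis Overview.}
The analysis needs two lemmas.
The first says that distance in a solution of the program certifies low rank.
This is the only place where Theorem~\ref{thm:boolean} is used.

\begin{lemma}\label{lem:lowrank}
Let $\rho$ come from a solution of $\LP(G,A,\delta)$.
If $X,Y\subseteq U$ are nonempty and $\rho(X,Y)\geq\delta$, then $\rk_G(X,Y)<R_\delta$.
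\end{lemma}

The second is a statement about metrics, proved by ball growing as in Leighton and Rao~\cite{LR99}.

\begin{lemma}\label{lem:far}
Let $\rho$ be a pseudometric on $A$ with values in $[0,1]$ that satisfies~\eqref{eq:spread}.
In polynomial time one can find $X,Y\subseteq A$ with $|X|,|Y|\geq|A|/10$ and $\rho(X,Y)>\delta_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:reconstruct}]
Every recursive call is made on a polynomial obtained from $F$ by substituting constants.
We can therefore simulate its black box, and it is $w$-splittable by Lemma~\ref{lem:basic}(ii).
Lemmas~\ref{lem:lowrank} and~\ref{lem:far} give $R<R_{\delta_0}$.
So line~\ref{line:test} can be carried out by a rank test of size $R_{\delta_0}$, followed by the choice of a largest nonsingular submatrix.
If $R=0$, then $G=0$.

Suppose that $R\geq1$.
Over $\F(W)$, write $G=g^{\top}h$, where $g$ and $h$ are vectors of $R$ polynomials in $X$ and in $Y$, respectively.
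Let $\Gamma$ be the matrix with rows $g(\alpha_a)^{\top}$, and let $H$ be the matrix with columns $h(\beta_b)$.
Then
\[
u^{\top}=g^{\top}H,\qquad v=\Gamma h,\qquad M=\Gamma H.
\]
The matrix $M$ takes the nonsingular value $M_0$ at $W=\gamma$.
Hence $M$, $\Gamma$ and $H$ are invertible over $\F(W)$, and
\begin{equation}\label{eq:skeleton}
G=u^{\top}M^{-1}v.
\end{equation}

We remove the inverse by Strassen's method~\cite{Strassen73}.
The entries of $I-M_0^{-1}M$ vanish at $\gamma$.
As a power series in $W-\gamma$, we thus have $M^{-1}=\sum_{i\geq0}(I-M_0^{-1}M)^iM_0^{-1}$, and the $i$th term has no monomial of degree below $i$.
Since $G$ has degree at most $nd$, line~\ref{line:return} describes exactly $G$.
To truncate, we replace every gate by its homogeneous components in $W-\gamma$ of degrees $0,\ldots,nd$.
This multiplies the circuit size by $O((nd)^2)$.

For $\delta=\delta_0$, the parameters in~\eqref{eq:parameters} satisfy
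\[
L=O(\Lambda^2),\qquad t=O(\Lambda^{48}),\qquad q=O(\Lambda^{49}),\qquad R_{\delta_0}=2^{O(\Lambda^{50})}.
\]
A call solves its linear program in time $2^{O(\Lambda^{50})}$.
It makes $R^2+2R$ recursive calls, each on at most $0.9|U|$ variables.
Each level of the recursion therefore multiplies the time and the circuit size by at most $2^{O(\Lambda^{50})}$.
There are $O(\log n)$ levels, which gives the bound $2^{O(\Lambda^{51})}$.
\end{proof}

\paragraph*{Proving Lemma~\ref{lem:lowrank}.}
We shrink both sides until the program has a distribution on what remains.

\begin{proof}[Proof of Lemma~\ref{lem:lowrank}]
Suppose that $\rk_G(X,Y)\geq 2^{\ell^2t}$.
Apply the last assertion of Lemma~\ref{lem:extract}, treating the variables outside $X\cup Y$ as scalars.
It gives $X'\subseteq X$ with $|X'|=\ell t$ and $\rk_G(X',Y)\geq2^{\ell t}$.
A second application, with the sides exchanged, gives $Y'\subseteq Y$ with $|Y'|=t$ and
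\begin{equation}\label{eq:witness}
\rk_G(X',Y')\geq2^t.
\end{equation}

The set $Q\triangleq X'\cup Y'$ has size $q$.
Draw $S_1,\ldots,S_L$ independently from $\mu_Q$.
By~\eqref{eq:local}, a pair in $X'\times Y'$ is separated by none of them with probability at most $(1-\delta)^L\leq n^{-2}$.
There are fewer than $n^2$ pairs, so for some outcome all of them are separated.

Now regard $G$ as a polynomial in $Q$ over the field $\F(U\setminus Q)$.
Each $S_i$ has rank at most $w\leq2^k$, and $X'$ is a Boolean combination of the $S_i$.
Theorem~\ref{thm:boolean} gives $\rk_G(X',Y')\leq2^{c(Lk\ell)^{12}}<2^t$, contradicting~\eqref{eq:witness}.
\end{proof}

\paragraph*{Proving Lemma~\ref{lem:far}.}
We cover most of $A$ by separated clusters of small diameter and divide the clusters into two groups.

\begin{proof}[Proof of Lemma~\ref{lem:far}]
While points of $A$ remain, choose one of them, and let $B_i$ be the set of remaining points within distance $i\delta_0$ of it.
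Take the least $i\geq0$ with $|B_{i+1}|\leq1.1|B_i|$.
Declare $B_i$ a cluster and remove $B_{i+1}$.
Since $1\leq|B_0|$ and $|A|\leq n$, we have $i\leq\log_{1.1}n$.
So every cluster has diameter at most $1/10$.
Distinct clusters are at distance greater than $\delta_0$, and together the clusters contain at least $10/11$ of $A$.

If a cluster contains a fraction $\theta$ of $A$, then~\eqref{eq:spread} gives $4/9\leq1-\frac{9}{10}\theta^2$, and hence $\theta<0.8$.
If some cluster contains at least a tenth of $A$, let $X$ be that cluster.
Otherwise add clusters to $X$ until it first contains at least a tenth of $A$, at which point it contains less than a fifth.
In both cases the union $Y$ of the other clusters contains at least a fraction $10/11-0.8>0.1$ of $A$.
\end{proof}

\section{The Rank of Boolean Combinations of Cuts}\label{sec:boolean}
Given cuts $S_1,\ldots,S_L$, the \emph{label} $\chi(v)\in\{0,1\}^L$ of a variable $v$ records which of them contain $v$.

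\paragraph*{Analysis Overview.}
The main lemma treats a multilinear polynomial in which all labels are distinct and a sizeable set of variables has full rank.

\begin{lemma}\label{lem:grid}
There is an absolute constant $c_0$ with the following property.
Let $P$ be a multilinear polynomial over a field $\K$ in the variables $N$.
Let $S_1,\ldots,S_L\subseteq N$ have rank at most $2^k$, and suppose that they give distinct labels to all variables.
Let $\lambda\geq Lk$ be an integer.
If $T\subseteq N$ satisfies $\rk_P(T)=2^{|T|}$ and $|N|\leq\lambda|T|$, then $|T|\leq c_0\lambda^{10}$.
\end{lemma}

The general case reduces to this one by two extractions, one on each side of the cut.

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
Let $\sigma\triangleq Lk$ and $Y\triangleq V\setminus X$.
No label occurs in both $X$ and $Y$.
Call a polynomial $G$ in the variables $U\subseteq V$ \emph{admissible} if $\rk_G(S_i\cap U)\leq2^k$ for every $i$.

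We first describe a reduction step.
Let $G$ be admissible in the variables $X'\cup Y'$, where no label occurs in both $X'$ and $Y'$, and suppose that $\rk_G(X')\geq2^{\ell\sigma s}$.
Lemma~\ref{lem:extract} gives a set $T_0\subseteq X'$ of size $\sigma s$ and a polynomial $G'$ in $T_0\cup Y'$.
This polynomial is multilinear in $T_0$, and the $2^{|T_0|}$ rows of its coefficient matrix across $T_0$ are independent.
It is admissible by Lemma~\ref{lem:extract}(iii) and Lemma~\ref{lem:basic}(i).

Let $C\subseteq T_0$ be the set of all variables of $T_0$ with some given label, which occurs in $T_0$.
No variable of $Y'$ has this label, so $C$ is an intersection of $L$ of the cuts or their complements within $T_0\cup Y'$.
Thus $\rk_{G'}(C)\leq2^\sigma$.
On the other hand, the independent rows indexed by subsets of $C$ form a submatrix of the coefficient matrix across $C$, so $\rk_{G'}(C)\geq2^{|C|}$.
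It follows that $|C|\leq\sigma$, and therefore $T_0$ contains a set $T$ of $s$ variables with distinct labels.
Set the variables of $T_0\setminus T$ to zero.
The result is an admissible polynomial in $T\cup Y'$ that is multilinear in $T$ and has rank $2^s$ across $T$.
Its degrees in the variables of $Y'$ have not increased.

Now let $\lambda\triangleq2\ell\sigma$ and $\tau\triangleq\lfloor c_0\lambda^{10}\rfloor+1$, and suppose that $\rk_F(X)\geq2^{\ell^2\sigma^2\tau}$.
Apply the reduction step to the side $X$ with $s=\ell\sigma\tau$.
The resulting polynomial has rank $2^{\ell\sigma\tau}$ across $Y$, so we can apply the step again, to the side $Y$ with $s=\tau$.
We obtain an admissible multilinear polynomial in $(\ell\sigma+1)\tau\leq\lambda\tau$ variables with distinct labels, in which a set of $\tau$ variables has rank $2^\tau$.
This contradicts Lemma~\ref{lem:grid}.
Hence $\rk_F(X)<2^{\ell^2\sigma^2\tau}$, and $\ell^2\sigma^2\tau=O((Lk\ell)^{12})$.
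\end{proof}

\paragraph*{Proving Lemma~\ref{lem:grid}.}
Let $Y\triangleq N\setminus T$, and fix the parameters
\[
p\triangleq\frac{1}{16\lambda},\qquad b\triangleq512\lambda^3,\qquad m\triangleq\lceil2\log b\rceil .
\]

We begin with the rows of the grid.
Order $N$ lexicographically by labels, with $1$ before $0$.
By Lemma~\ref{lem:prefix}, every prefix has rank at most $2^{Lk}\leq2^\lambda$.
Cut the order into consecutive intervals $B_1,\ldots,B_r$ of length $b$, where the last may be shorter, and call them \emph{rows}.
A row is a prefix or the difference of two prefixes, so
\begin{equation}\label{eq:rows}
\rk_P(B_i)\leq2^{2\lambda}\qquad\text{and}\qquad r\leq\lambda|T|/b+1.
\end{equation}

Next come the columns.
Choose a uniformly random linear map $\varphi\colon\F_2^L\to\F_2^m$, and call the fibers of $\varphi\circ\chi$ \emph{columns}.
Two distinct variables share a column with probability $2^{-m}\leq b^{-2}$.
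Call a row \emph{good} if its variables lie in distinct columns.
Each row is good with probability more than $1/2$.
We may therefore fix $\varphi$ so that the set $T^{\mathrm{g}}$ of variables of $T$ in good rows has size at least $|T|/2$.

Each coordinate of $\varphi\circ\chi$ is the indicator of a symmetric difference of at most $L$ of the cuts.
By expanding a balanced binary tree of symmetric differences, we can write this set as a formula with at most $4L^2$ leaves.
A column is an intersection of $m$ such sets or their complements, and there are $2^m\leq2b^2$ columns.
Since $L^2k\leq\lambda^2$, every union $C$ of columns satisfies
\begin{equation}\label{eq:columns}
\log\rk_P(C)\leq8mb^2\lambda^2.
\end{equation}

Given a union $C$ of columns, define
\[
Z\triangleq C\cap T^{\mathrm{g}},\qquad Z_i\triangleq Z\cap B_i,\qquad Y_i\triangleq Y\cap B_i.
\]
Let $P_i$ be obtained from $P$ by setting the variables of $(T\cap B_i)\setminus Z_i$ to zero.
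View $P_i$ as a polynomial in the variables outside $Y_i$, and let $\cW_i\subseteq\K[Y_i]$ be the span of its coefficients.
This space is nonzero, because $P$ remains nonzero even when all of $T$ is set to zero.

Take a shortest decomposition of $P$ across $B_i$.
After the substitution, each of its factors on the side $B_i$ has at most $2^{|Z_i|}$ coefficients in $\K[Y_i]$, and these coefficients span a space that contains $\cW_i$.
By~\eqref{eq:rows},
\begin{equation}\label{eq:dimension}
\dim\cW_i\leq2^{2\lambda+|Z_i|}.
\end{equation}
The space $\cW_i$ depends on $C$ only through $Z_i$.
For each possible $Z_i$, fix a derivative basis $\cB_i$ of $\cW_i$.
As $P$ is multilinear, $\cB_i$ is a family of subsets of $Y_i$, and it is closed under taking subsets.
Finally, let
\[
\nu_i\triangleq|\{J\in\cB_i\colon J\subseteq C\}|\geq 1 .
\]

The following lemma bounds the rank of $C$ from below, with a separate loss for each row.

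\begin{lemma}\label{lem:product}
For every union $C$ of columns, $2^{|Z|}\leq\rk_P(C)\prod_{i=1}^r\nu_i$.
\end{lemma}
\begin{proof}
For $I\subseteq Z$, let $P^I\in\K[Y]$ be the coefficient in $P$ of the monomial $\prod_{v\in I}v$, where $P$ is viewed as a polynomial in $T$.
These $2^{|Z|}$ polynomials are linearly independent, since $\rk_P(T)=2^{|T|}$.
By the definition of $\cW_i$, each $P^I$ lies in $\cW_i\otimes\K[Y\setminus Y_i]$.
This holds for every $i$, so $P^I\in\cW_1\otimes\cdots\otimes\cW_r$.

Let $\cB\triangleq\{J_1\cup\cdots\cup J_r\colon J_i\in\cB_i\}$.
Take a product basis of $\cW_1\otimes\cdots\otimes\cW_r$.
The matrix of its derivatives $\partial^J$, for $J\in\cB$, is a Kronecker product of $r$ nonsingular matrices.
It follows that the matrix
\[
\Omega\triangleq\big(\partial^JP^I\big)_{I\subseteq Z,\;J\in\cB}
\]
has rank $2^{|Z|}$ over $\K(Y)$.

Group the indices $J\in\cB$ by the value $J_0$ of $J\cap C$.
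Since every $\cB_i$ is closed under subsets, there are exactly $\prod_i\nu_i$ groups.
It suffices to show that each group spans a submatrix of $\Omega$ of rank at most $\rk_P(C)$.

Take a shortest decomposition $P=\sum_a g_ah_a$ with $g_a\in\K[C]$ and $h_a\in\K[N\setminus C]$.
Since $I\subseteq C$, we have $P^I=\sum_a g_a^I\,\bar h_a$.
Here $g_a^I\in\K[Y\cap C]$ is the corresponding coefficient of $g_a$, and $\bar h_a\in\K[Y\setminus C]$ is $h_a$ with the variables of $T$ set to zero.
Within the group of $J_0$,
\[
\partial^JP^I=\sum_a\big(\partial^{J_0}g_a^I\big)\big(\partial^{J\setminus C}\bar h_a\big).
\]
The first factor depends only on $I$ and the second only on $J$, which proves the required bound.
\end{proof}

For a random $C$, the loss turns out to be only about half of $|Z|$.

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Form $C$ by including each column independently with probability $p$.
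Then $\E|Z|=p|T^{\mathrm{g}}|\geq p|T|/2$.

Consider a good row $B_i$.
Its variables lie in distinct columns, so they belong to $C$ independently.
Condition on $Z_i$.
This determines $\cB_i$, while $C\cap Y_i$ remains an independent sample of $Y_i$ at rate $p$.
By the Cauchy--Schwarz inequality,
\[
\E[\nu_i\mid Z_i]=\sum_{J\in\cB_i}p^{|J|}
\leq\Big(|\cB_i|\sum_{J\subseteq Y_i}p^{2|J|}\Big)^{1/2}
=\Big(|\cB_i|\,(1+p^2)^{|Y_i|}\Big)^{1/2}.
\]
Using Jensen's inequality, the bound~\eqref{eq:dimension}, and $\log(1+p^2)\leq2p^2$, we get
\[
\E\log\nu_i\leq\lambda+\tfrac12\E|Z_i|+p^2|Y_i|.
\]
In a row that is not good we have $Z_i=\varnothing$, and so $\log\nu_i\leq2\lambda$ by~\eqref{eq:dimension}.

Take logarithms and expectations in Lemma~\ref{lem:product}.
With~\eqref{eq:rows}, \eqref{eq:columns} and $|Y|\leq\lambda|T|$, this gives
\[
\E|Z|\leq8mb^2\lambda^2+2\lambda\Big(\frac{\lambda|T|}{b}+1\Big)+\tfrac12\E|Z|+p^2\lambda|T|.
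\]
The parameters were chosen so that $2\lambda^2/b=p^2\lambda=p/16$.
Moving $\tfrac12\E|Z|$ to the left, we obtain
\[
\frac{p|T|}{4}\leq8mb^2\lambda^2+2\lambda+\frac{p|T|}{8}.
\]
Therefore $|T|\leq128\lambda\,(8mb^2\lambda^2+2\lambda)$.
Since $b=O(\lambda^3)$ and $m=O(\lambda)$, this is $O(\lambda^{10})$.
\end{proof}

\section{Subexponential Order-Finding}\label{sec:order}
To produce an order we need cuts with no undecided variables.
We obtain them by choosing a thin layer between the two far-apart sets.

\begin{lemma}\label{lem:globalcut}
Let $F$ be $w$-splittable and let $A\subseteq V$ with $|A|\geq2$.
In time $2^{O(n^{12/13}\Lambda^{50})}$ one can find $S\subseteq V$ with
\[
|S\cap A|,\;|A\setminus S|\geq|A|/10\qquad\text{and}\qquad\rk(S)\leq2^{O(n^{12/13}\Lambda^{50})}.
\]
\end{lemma}
\begin{proof}
Let $s\triangleq\lceil n^{1/13}\rceil$ and $\delta\triangleq\delta_0/s$.
In~\eqref{eq:parameters} we now have $L=O(n^{1/13}\Lambda^2)$ and $t=O(n^{12/13}\Lambda^{48})$.
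Hence both $R_\delta$ and the time needed to solve $\LP(F,A,\delta)$ are $2^{O(n^{12/13}\Lambda^{50})}$.
Solve this program, and let $X,Y\subseteq A$ be given by Lemma~\ref{lem:far}.

The layers $W_j\triangleq\{v\in V\colon j\delta<\rho(v,X)\leq(j+1)\delta\}$, for $0\leq j<s$, are disjoint.
Choose one with $|W_j|\leq n/s$, and let
\[
S\triangleq\{v\in V\colon\rho(v,X)\leq j\delta\},\qquad S'\triangleq\{v\in V\colon\rho(v,X)>(j+1)\delta\}.
\]
Then $X\subseteq S$ and $Y\subseteq S'$, which gives the balance condition.
The triangle inequality gives $\rho(S,S')>\delta$, so $\rk(S,S')<R_\delta$ by Lemma~\ref{lem:lowrank}.
Finally, add the variables of $W_j$ to $S'$ one at a time.
By Lemma~\ref{lem:basic}(iii),
\[
\rk(S)\leq R_\delta\,(d+1)^{n/s}=2^{O(n^{12/13}\Lambda^{50})}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
We run the recursion of~\cite{AS26}, starting from $A=V$.
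Given $A$ with $|A|\geq2$, compute a cut $S$ of the original polynomial $F$ by Lemma~\ref{lem:globalcut}.
Order $A\cap S$ and $A\setminus S$ recursively, and place the former first.
This uses $n-1$ cuts, and the recursion has depth $O(\log n)$.

For any variable $v$, the pieces that contain $v$ and their cuts satisfy the hypotheses of Lemma~\ref{lem:prefix}.
So every prefix has rank at most $2^{O(n^{12/13}\Lambda^{50}\log n)}$.
By Nisan's characterization~\cite{Nisan91}, $F$ has an ROABP of width $2^{O(n^{12/13}\Lambda^{51})}$ in this order.
\end{proof}

\appendix
\section{Missing Proofs: Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
For (i), a decomposition for $(X,Y)$ is also one for $(X',Y')$ once the omitted variables are treated as scalars.
For (ii), substitute the constants into a shortest decomposition across $S$.

For (iii), write the coefficient matrix for $(X,Y)$ as $M(v)=\sum_{j=0}^dM_jv^j$, where the $M_j$ do not involve $v$.
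The coefficient matrix for $(X,Y\cup\{v\})$ is $[M_0\mid\cdots\mid M_d]$.
Extend the field if necessary, and choose distinct constants $c_0,\ldots,c_d$.
By interpolation, the column space of this matrix is spanned by the columns of $M(c_0),\ldots,M(c_d)$.
Each of these $d+1$ matrices has rank at most $\rk(X,Y)$.

For (iv), the first two assertions follow from the definition.
Choose $\rk(S)$ columns that span the coefficient matrix across $S$.
This gives $F=\sum_{a\leq\rk(S)}g_ah_a$, where each $g_a\in\F[S]$ is the coefficient in $F$ of a monomial in $V\setminus S$.
Take the coefficient of that monomial in a shortest decomposition across $T$.
This writes $g_a$ as a sum of at most $\rk(T)$ products of a polynomial in $S\cap T$ and a polynomial in $S\setminus T$.
Hence $\rk(S\cap T)\leq\rk(S)\rk(T)$.
The bound for $S\cup T$ follows by taking complements.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
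Let $\omega_e\triangleq(\partial^eg_1,\ldots,\partial^eg_R)$, and let $\prec$ be the graded lexicographic order on $\mathbb{N}^X$.
Let $\cB$ consist of those $e$ for which $\omega_e$ is not in the $\K(X)$-span of the vectors $\omega_f$ with $f\prec e$.
At the origin, the vectors $\omega_e$ list the coefficients of the $g_a$, and so they have rank $R$.
Their rank over $\K(X)$ is therefore also $R$.
This proves that $|\cB|=R$ and that (i) holds.

For (ii), let $\mathbf{1}_v$ denote the unit vector of $v$.
It suffices to show that if $e\notin\cB$, $e_v=0$ and $j\geq1$, then $e+j\mathbf{1}_v\notin\cB$.
After clearing denominators, we have
\[
\kappa\,\omega_e=\sum_{f\prec e}\kappa_f\,\omega_f
\]
with polynomials $\kappa\neq0$ and $\kappa_f$.
Apply $\partial^{j\mathbf{1}_v}$ and the Leibniz rule.
Since $e_v=0$, the left side becomes $\kappa\,\omega_{e+j\mathbf{1}_v}$ plus a combination of the vectors $\omega_{e+i\mathbf{1}_v}$ with $i<j$.
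The right side becomes a combination of the vectors $\omega_{f+i\mathbf{1}_v}$ with $f\prec e$ and $i\leq j$.
All of these other indices precede $e+j\mathbf{1}_v$, so $e+j\mathbf{1}_v\notin\cB$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
First treat all the assignments as indeterminates.
A shortest decomposition $F=\sum_jg_jh_j$ factors the matrix as $\Gamma H$, where $\Gamma_{aj}=g_j(\alpha_a)$ and $H_{jb}=h_j(\beta_b)$.
Its rank is thus at most $\rk(X,Y)$.
The larger minors vanish identically, so the same bound holds for every actual assignment.

Let $R_0\triangleq\rk(X,Y)$, and consider the matrix formed from $R_0$ indeterminate assignments on each side.
The $g_j$ are linearly independent and so are the $h_j$, which makes both square factors nonsingular.
This matrix therefore has a nonzero minor of order $R_1\triangleq\min\{R,R_0\}$.
All minors of one order coincide up to renaming the assignments, so the leading minor of order $R_1$ is a nonzero polynomial.
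Its degree is at most $Rnd$.
By the Schwartz--Zippel lemma~\cite{Schwartz80,Zippel79}, it vanishes at the random assignment with probability at most $Rnd/|\Sigma|$.
\end{proof}

\end{document}
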